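\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{para}[equation]{}

\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\rk}{rk}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\bA{\mathbb A}
\newcommand\bP{\mathbb P}
\newcommand\cO{\mathcal O}
\newcommand\cN{\mathcal N}
\newcommand\pH{{}^{\mathfrak p}\mathcal H}

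\begin{document}

\title{The $p$-curvature conjecture for twisted Gauss--Manin connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Grothendieck--Katz conjecture asks whether an algebraic connection has finite monodromy as soon as almost all of its $p$-curvatures are zero. Katz proved this for Gauss--Manin connections, and the Chudnovskys and Andr\'e proved it in rank one. We prove a common generalization: the conjecture holds for the Gauss--Manin connection of any morphism with coefficients in any rank one local system, and also after an exponential twist. We prove the Bombieri--Dwork conjecture for all irreducible subquotients of these connections. For a family of curves with virtually solvable coefficients, we show that the $p$-curvatures generate the Lie algebra of the differential Galois group. The main step is that the cohomology jump loci of a globally nilpotent connection are finite unions of torsion translates of subtori.
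\end{abstract}

\maketitle

\section{Introduction}

Let $A(x)$ be a square matrix of rational functions over a number field, and consider the system
$$\frac{d\boldsymbol y}{dx}=A(x)\boldsymbol y.$$
Modulo almost every prime $p$, the obstruction to a full set of rational solutions is a matrix, the $p$-curvature. Grothendieck conjectured that all solutions in characteristic zero are algebraic if this obstruction is zero for almost all $p$ (see \cite[Introduction]{K72}). The same question can be asked of an integrable connection on any smooth complex variety. The expected conclusion is then that the connection is regular and has finite monodromy.

Two large classes of equations are known to satisfy the conjecture, for unrelated reasons. Katz \cite{K72} treated Gauss--Manin connections by comparing the $p$-curvature with the Kodaira--Spencer map. The Chudnovskys \cite{CC}, Andr\'e \cite{A04} and Bost \cite{B01} treated connections of rank one, and then those with virtually solvable monodromy, by Diophantine approximation. There are further results for local systems with rigidity properties \cite{K96,FK,EG} and for generic curves \cite{Sh,PSW}. Tang \cite{T} obtained a theorem in every rank on $\bP^1-\{0,1,\infty\}$ by imposing a convergence condition at the exceptional primes as well.

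Here we prove the conjecture, with no condition at the exceptional primes, for a class of equations containing both the Gauss--Manin connections and the rank one local systems.

\begin{thm}[Theorem \ref{main}]
Let $f\colon Y\to X$ be a morphism of smooth complex varieties, and let $L$ be a rank one local system on $Y$, of finite or infinite order. If almost all $p$-curvatures of the Gauss--Manin connection $R^nf_*L$ vanish, then it has finite monodromy.
\end{thm}

For trivial $L$ this is Katz's theorem, and for $f=\mathrm{id}$ it is the theorem of the Chudnovskys and Andr\'e. Both are used in the proof. The solutions of these equations are Euler integrals $\int_\gamma\Phi\,\eta$, where $\gamma$ is a twisted cycle in a fibre of $f$, the form $\eta$ is algebraic, and $\Phi$ is a multivalued function with algebraic logarithmic derivative. We may also multiply $\Phi$ by the exponential of a rational function (Theorem \ref{exp}).

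When $L$ has infinite order, $R^nf_*L$ is in general neither solvable nor rigid, and it has no integral structure to which Katz's argument could be applied. Nor does the hypothesis force $L$ to have finite order (Example \ref{ex2}). We show instead that $L$ can be moved to a point of finite order without changing $R^nf_*L$.

This step needs only that almost all $p$-curvatures are nilpotent. The Bombieri--Dwork conjecture (see \cite{A89}) predicts that such \emph{globally nilpotent} connections come from geometry, and we obtain the following case of it.

\begin{thm}[Theorem \ref{BD}]
Let $V$ be a local system on $Y$ with virtually solvable monodromy. Every irreducible globally nilpotent subquotient of a tensor construction on the $R^nf_*V$ is of geometric origin.
\end{thm}

Katz \cite{K82} refined Grothendieck's conjecture to a description of the Lie algebra of the differential Galois group of an arbitrary connection. For single integrals we prove this refinement.

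\begin{thm}[Theorem \ref{curves} and Corollary \ref{lie}]
Suppose moreover that the fibres of $f$ are curves. Then Grothendieck's conjecture holds for every subquotient of a tensor construction on the $R^nf_*V$, and the $p$-curvatures of such a subquotient generate the Lie algebra of its differential Galois group.
\end{thm}

The general conjecture remains open. So does the case of an arbitrary subquotient of $R^nf_*L$ in relative dimension at least two, which is unknown even for trivial $L$ (see \cite[Section 1]{EG}). The second theorem reduces that case to the one with trivial coefficients, which Andr\'e \cite{A04} has proved under a connectedness hypothesis on motivic Galois groups.

Our main tool is Theorem \ref{jump}: if $M$ is globally nilpotent, then the loci of rank one local systems $L$ where the cohomology of $M\otimes L$ jumps are finite unions of torsion translates of subtori. For trivial $M$ this is due to Simpson \cite{Si} in the projective case and to Budur--Wang \cite{BW} in general; Pink and Roessler \cite{PR} gave a proof of Simpson's result by reduction modulo $p$. Versions are known for coefficients of geometric origin \cite{Sc} and for arithmetic $\ell$-adic coefficients \cite{EK}. Neither property is known for a globally nilpotent connection.

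We use convolution on the Albanese variety, following Gabber--Loeser \cite{GL} and Kr\"amer--Weissauer \cite{KW}. A suitable exterior convolution power of a perverse sheaf has no cohomology for general $L$, so its constituents restrict to sums of rank one local systems along cosets of subgroups. These rank one systems control the position of the jump loci. The new point is that they inherit global nilpotence, and hence have finite order. Earlier results in which an integral transform reduces a $p$-curvature problem to a simpler one, such as those on middle convolution in \cite{K96,DR}, rely on inverting the transform. For an arbitrary $f$ there is no inverse.

In section \ref{sec_state} we give the definitions and precise statements, and deduce the description of the Lie algebra. Section \ref{sec_nil} shows that global nilpotence is preserved by the operations on constructible sheaves that we need. In section \ref{sec_tors} we prove the theorem on jump loci. In section \ref{sec_def} we use it to deform the coefficients, and we prove the first two theorems above. Section \ref{sec_curves} treats families of curves, section \ref{sec_exp} treats exponential twists, and section \ref{sec_ex} contains examples.

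\section{Statement of the main results}\label{sec_state}

Varieties are complex, quasi-projective and possibly disconnected. Local systems are complex and of finite rank. On a smooth variety we identify a local system with the regular singular algebraic connection attached to it in \cite{D70}. The \emph{constituents} of an object are its simple subquotients.

\subsection{The $p$-curvature and twisted Gauss--Manin connections}

\begin{para}
Let $(E,\nabla)$ be a vector bundle with integrable connection on a smooth variety, and choose a model over a finitely generated ring $R\subset\C$. At a closed point $s\in\Spec R$ of residue characteristic $p$, the $p$-curvature sends a vector field $\xi$ to the $\cO$-linear endomorphism
$$\psi_s(\xi)=\nabla(\xi)^p-\nabla(\xi^p).$$
These endomorphisms commute and depend $p$-linearly on $\xi$ \cite[Section 5]{K70}.
\end{para}

\begin{defn}
The connection has \emph{vanishing $p$-curvatures} if $\psi_s=0$ for all closed points $s$ in a dense open subset of $\Spec R$. It is \emph{globally nilpotent} if the $\psi_s(\xi)$ are nilpotent for all closed points $s$ in such a subset.
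\end{defn}

\begin{para}\label{facts}
Both conditions are independent of the model and can be tested on a dense open subset of the variety. They hold for local systems with finite monodromy, and they pass to direct sums, subquotients, tensor products, duals and pull-backs. In rank one they coincide. Global nilpotence also passes to extensions, and it implies regularity \cite[Thm.~13.0]{K70}.
\end{para}

\begin{para}
Let $X$ be smooth and connected. We call $f\colon Y\to X$ \emph{good} if $Y$ is the complement of a relative simple normal crossings divisor $D$ in a smooth projective $X$-scheme $\overline Y$. Any morphism from a smooth variety to $X$ becomes good over a dense open subset of $X$. Our results are unaffected by shrinking $X$, and we shrink it whenever this is convenient.

A good morphism is a locally trivial fibration in the complex topology. For a local system $V$ on $Y$, the sheaf $R^nf_*V$ is then a local system with stalks $H^n(Y_x,V)$. It corresponds to the Gauss--Manin connection on relative de Rham cohomology \cite[II.6, II.7]{D70}. We write $\langle R^\bullet f_*V\rangle^\otimes$ for the smallest full subcategory of local systems on $X$ that contains all $R^nf_*V$ and is closed under direct sums, tensor products, duals and subquotients.

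An irreducible local system on $X$ is \emph{of geometric origin} if, on a dense open subset, it is a constituent of $R^mh_*\C$ for some good morphism $h$.
\end{para}

We use the two classical cases of the conjecture in the following form.

\begin{theorem}[Chudnovsky--Chudnovsky, Andr\'e, Bost]\label{solv}
A local system with virtually solvable monodromy and vanishing $p$-curvatures has finite monodromy. In particular, a globally nilpotent local system of rank one has finite order.
\end{theorem}

See \cite{CC}, \cite[Section 6]{A04} and \cite[2.4.2]{B01}; the passage from number fields to $\C$ is in \cite[Section 7]{A04}.

\begin{theorem}[Katz {\cite[Thms.~5.1, 5.7]{K72}}]\label{katz}
Let $f$ be good, and let a finite group $G$ act on $\overline Y$ over $X$, preserving $D$. Let $\rho$ be an irreducible complex representation of $G$. If the $\rho$-isotypic part of $R^nf_*\C$ has vanishing $p$-curvatures, then it has finite monodromy.
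\end{theorem}

\begin{para}
The rank one local systems on $Y$ form the diagonalizable algebraic group $\Char(Y)=H^1(Y,\C^\times)$. A \emph{torsion coset} in a diagonalizable group is a connected component of a closed subgroup. Equivalently, it is the translate of a subtorus by a point of finite order. Points of finite order are Zariski dense in a torsion coset. The preimage of a torsion coset under a homomorphism is a finite union of torsion cosets.

Every point $t$ lies in a smallest torsion coset $Z(t)$, namely the component through $t$ of the Zariski closure of the group generated by $t$.
\end{para}

\subsection{The main theorems and a Tannakian consequence}

Let $f\colon Y\to X$ be good.

\begin{theorem}\label{main}
Let $V$ be a semisimple local system on $Y$ with virtually solvable monodromy, for instance any local system of rank one. If $R^nf_*V$ has vanishing $p$-curvatures, then it has finite monodromy.
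\end{theorem}

In the next two theorems $V$ need not be semisimple.

\begin{theorem}\label{BD}
Let $V$ have virtually solvable monodromy. Every irreducible globally nilpotent object of $\langle R^\bullet f_*V\rangle^\otimes$ is of geometric origin.
\end{theorem}

\begin{theorem}\label{curves}
Let $V$ have virtually solvable monodromy, and suppose that the fibres of $f$ have dimension at most one. Every object of $\langle R^\bullet f_*V\rangle^\otimes$ with vanishing $p$-curvatures has finite monodromy.
\end{theorem}

All three rest on the following result.

\begin{theorem}\label{jump}
Let $M$ be a globally nilpotent local system on a smooth variety $Y$. For all $i$ and $k$, the set
$$\{L\in\Char(Y):\ \dim H^i(Y,M\otimes L)\ge k\}$$
is a finite union of torsion cosets.
\end{theorem}

For a connection $H$ on $X$, let $G_{\mathrm{gal}}\subset\mathrm{GL}(H_{\C(X)})$ be its differential Galois group in the sense of \cite{K82}.

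\begin{corollary}\label{lie}
In the situation of Theorem \ref{curves}, let $H$ be any object of $\langle R^\bullet f_*V\rangle^\otimes$. Then $\Lie G_{\mathrm{gal}}$ is the smallest algebraic Lie subalgebra of $\End(H_{\C(X)})$ whose reductions contain almost all $p$-curvatures of $H$.
\end{corollary}

\begin{proof}
Katz deduces this description from Grothendieck's conjecture in \cite[Thm.~10.2]{K82}; see also \cite[Prop.~3.2.2]{A04}. His argument applies the conjecture only to an object of the Tannakian category generated by $H$. Theorem \ref{curves} covers every such object.
\end{proof}

\section{Nilpotence: an application of Katz's theory of direct images}\label{sec_nil}

We show that globally nilpotent local systems generate a class of constructible complexes that is stable under convolution and under passage to perverse constituents.

\subsection{Direct images of local systems}

\begin{para}\label{ext}
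Let $D$ be a simple normal crossings divisor in a smooth variety $\overline Y$, and let $V$ be a globally nilpotent local system on $Y=\overline Y-D$. Let $(E,\nabla)$ be its logarithmic extension to $\overline Y$ whose residues have eigenvalues with real part in $[0,1)$. For a logarithmic vector field $\xi$, the operator $\psi_s(\xi)$ is an endomorphism of the reduction of $E$. For almost all $s$ it is nilpotent on a dense open subset, and hence everywhere.
\end{para}

The next statement is the logarithmic form of \cite[Thm.~5.10]{K70}, with the same proof.

\begin{proposition}\label{push}
If $f\colon Y\to X$ is good and $V$ is globally nilpotent, then $R^nf_*V$ is globally nilpotent.
\end{proposition}

\begin{proof}
The connection $R^nf_*V$ is the $n$-th relative hypercohomology of the complex $\Omega^\bullet_{\overline Y/X}(\log D)\otimes E$. After shrinking $X$ and $\Spec R$, these sheaves are locally free and commute with reduction at $s$. We may also assume that $X$ is affine, with \'etale coordinates $x_1,\dots,x_d$.

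Cover $\overline Y$ by finitely many affine charts with \'etale coordinates $x_1,\dots,x_d$, $y_1,\dots,y_e$, in which $D$ is a union of hyperplanes $y_j=0$. On an affine open subset of a chart, the Gauss--Manin operator for $\partial/\partial x_i$ is induced by the endomorphism $1\otimes\nabla(\partial/\partial x_i)$ of the complex. Modulo $s$, the $p$-th power of this endomorphism is $1\otimes\psi_s(\partial/\partial x_i)$, which is nilpotent by \ref{ext}.

The Mayer--Vietoris sequences are compatible with the Gauss--Manin connection, and nilpotence passes to subquotients and extensions. Induction on the number of charts completes the proof.
\end{proof}

\begin{lemma}\label{boundary}
In the situation of \ref{ext}, let $j\colon Y\to\overline Y$ be the inclusion. The restriction of $R^ij_*V$ to each stratum $S$ of $D$ is globally nilpotent.
\end{lemma}

\begin{proof}
Near the generic point of $S$, choose \'etale coordinates $z_1,\dots,z_k,w_1,\dots,w_l$ in which $D$ is $z_1\cdots z_k=0$ and $S$ is $z_1=\dots=z_k=0$. The operators $\nabla(\partial/\partial w_a)$ induce a connection on $E|_S$ that commutes with the residues $N_1,\dots,N_k$. Its $p$-curvatures are the restrictions of the $\psi_s(\partial/\partial w_a)$. So it is globally nilpotent, and in particular regular.

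The analytic logarithmic de Rham complex of $E$ computes $Rj_*V$ \cite[II.3, II.6]{D70}. Along $S$, its subcomplex obtained by multiplying by the ideal $(z_1,\dots,z_k)$ is acyclic, because $N_b+m$ is invertible for every integer $m\ge1$. Hence $R^ij_*V|_S$ is the local system of the $i$-th cohomology of the Koszul complex of $N_1,\dots,N_k$ on $E|_S$. This is a subquotient of a direct sum of copies of $E|_S$.
\end{proof}

\subsection{Constructible complexes}

\begin{defn}
For a variety $Z$, let $\cN(Z)\subset D^b_c(Z,\C)$ be the full subcategory of complexes $K$ with the following property: $Z$ has a finite partition into smooth locally closed subvarieties on which all cohomology sheaves of $K$ are globally nilpotent local systems.
\end{defn}

\begin{proposition}\label{stable}\leavevmode
\begin{enumerate}
\item The categories $\cN$ are stable under shifts, cones, direct summands, tensor products, and the functors $f^*$ and $Rf_!$ for any morphism $f$. They are stable under $Rj_*$ for any immersion $j$.
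\item If $K\in\cN(Z)$, then each perverse cohomology sheaf $\pH^b(K)$ lies in $\cN(Z)$. Its constituents have the form $\IC(S,E)$, with $S$ smooth and $E$ globally nilpotent.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apart from the direct images, this follows from \ref{facts}.

For $Rf_!$ we use base change and Noetherian induction on the target, and excision on the source. This reduces us to a globally nilpotent local system $V$ and a good morphism $f$ of relative dimension $e$. Then $R^if_!V$ is dual to $R^{2e-i}f_*V^\vee$, and Proposition \ref{push} applies.

Next let $i\colon S\to Z$ be an immersion with $S$ smooth, and let $V$ be globally nilpotent on $S$. By resolution of singularities, $i=\pi\circ j'$ with $\pi$ proper and $j'$ the inclusion of the complement of a simple normal crossings divisor in a smooth variety. Thus $Ri_*V=R\pi_!Rj'_*V$ lies in $\cN(Z)$ by Lemma \ref{boundary}.

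Every object $K$ of $\cN$ is built from such objects $Ri_*V$ by shifts and cones. Indeed, if $S$ is a suitable smooth open subset of the support of $K$, the cone of $K\to Ri_*i^*K$ lies in $\cN$ and has smaller support. Since $Rj_*Ri_*V=R(ji)_*V$, the claim for $Rj_*$ follows.

(2) The perverse truncations are constructed by gluing from the ordinary truncations on strata, using cones and the functors in (1) \cite[1.4, 2.1]{BBD}. They therefore preserve $\cN$. In particular, kernels and cokernels of maps between perverse sheaves in $\cN$ lie in $\cN$, and so does $\IC(S,E)$ for globally nilpotent $E$.

Let $P\in\cN(Z)$ be perverse. We argue by Noetherian induction on its support. Choose a smooth connected open subset $j\colon S\to Z$ of the support, of dimension $d$, on which $P=E[d]$ for a globally nilpotent local system $E$. The cokernel of $\pH^0(j_!E[d])\to P$ lies in $\cN$ and has smaller support. The constituents of $\pH^0(j_!E[d])$ occur among those of the $\pH^0(j_!E'[d])$, where $E'$ runs over the constituents of $E$. Each $\pH^0(j_!E'[d])$ surjects onto the simple object $\IC(S,E')$, and the kernel lies in $\cN$ and has smaller support. This proves the claim.
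\end{proof}

\section{Torsion: an application of the theorem of the Chudnovskys and Andr\'e}\label{sec_tors}

\subsection{Review of perverse sheaves on semi-abelian varieties}

\begin{para}
Let $A$ be a semi-abelian variety. For $K\in D^b_c(A,\C)$ and $L$ in the torus $\Char(A)$, put
$$h^i(K,L)=\dim H^i_c(A,K\otimes L).$$
The complex $R\Gamma_c(A,K\otimes L)$ is the fibre at $L$ of a perfect complex on $\Char(A)$. So the functions $h^i(K,\cdot)$ are upper semicontinuous, and their alternating sum $\chi(K)$ is independent of $L$.

If $B\subset A$ is a semi-abelian subvariety, then restriction $\Char(A)\to\Char(B)$ is surjective with kernel $\Char(A/B)$. We call a subset of $\Char(A)$ \emph{small} if it is contained in a finite union of cosets $L_0\cdot\Char(A/B)$, with $B\neq0$ and $L_0$ of finite order.
\end{para}

We need two results, neither of which involves arithmetic. For tori they go back to \cite{GL}, and for abelian varieties see \cite{KW,Sc}.

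\begin{theorem}\label{structure}
Let $P$ be a perverse sheaf on $A$.
\begin{enumerate}
\item \textup{(Kr\"amer \cite{Kr})} For $L$ in a dense open subset of $\Char(A)$, we have $h^i(P,L)=0$ for all $i\ne0$. In particular $\chi(P)\ge0$.
\item \textup{(Liu--Maxim--Wang \cite{LMW})} If $P$ is simple and $\chi(P)=0$, then
$$P\cong\Lambda\otimes q^*P'[\dim B].$$
Here $B\ne0$ is a semi-abelian subvariety, $q\colon A\to A/B$ is the quotient map, $\Lambda\in\Char(A)$, and $P'$ is a simple perverse sheaf on $A/B$.
\end{enumerate}
\end{theorem}

\subsection{Generic vanishing outside torsion cosets}

\begin{lemma}\label{negl}
Let $K\in\cN(A)$, and suppose that $H^*_c(A,K\otimes L)=0$ for general $L$. Then this holds for all $L$ outside a small set.
\end{lemma}

\begin{proof}
For general $L$, the spectral sequence
\begin{equation}\label{ss}
H^a_c(A,\pH^b(K)\otimes L)\Longrightarrow H^{a+b}_c(A,K\otimes L)
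\end{equation}
is concentrated in the column $a=0$. Hence $\chi(\pH^b(K))=0$ for every $b$. As $\chi$ is additive and non-negative on perverse sheaves, every constituent $P$ of every $\pH^b(K)$ has $\chi(P)=0$. It suffices to prove the conclusion for each such $P$.

Write $P\cong\Lambda\otimes q^*P'[\dim B]$ as in Theorem \ref{structure}. Let $S'$ be a smooth dense open subset of the support of $P'$ on which $P'$ is a shifted local system. On $q^{-1}(S')$, the complex $P$ is then a shifted local system, and this local system is globally nilpotent by Proposition \ref{stable}(2). Its restriction to a fibre of $q$ is a non-zero direct sum of copies of the restriction of $\Lambda$. Hence $\Lambda|_B$ is globally nilpotent. By Theorem \ref{solv} it has finite order.

A non-trivial rank one local system on $B$ has no cohomology. So $Rq_!(P\otimes L)=0$ unless $L|_B\cong\Lambda|_B^{-1}$. Since $\Lambda|_B$ has finite order, these $L$ form a translate of $\Char(A/B)$ by a point of finite order.
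\end{proof}

\begin{proposition}\label{GV}
Let $K\in\cN(A)$. Outside a small set, all the functions $h^i(K,\cdot)$ take their generic values.
\end{proposition}

\begin{proof}
By \eqref{ss} and Proposition \ref{stable}(2), it suffices to treat a perverse sheaf $P\in\cN(A)$, and to show that $h^i(P,L)=0$ for $i\ne0$ and $L$ outside a small set.

Put $c=\chi(P)$ and $k=c+1$, and let $m\colon A^k\to A$ be the addition map. The symmetric group $S_k$ acts on the convolution power $Rm_!(P^{\boxtimes k})$. Let $Q$ be the direct summand on which it acts by the sign character. By Proposition \ref{stable}(1), we have $Q\in\cN(A)$.

For $L\in\Char(A)$, let $H^+$ and $H^-$ be the even and odd parts of $H^*_c(A,P\otimes L)$. There is an $S_k$-equivariant isomorphism $m^*L\cong L^{\boxtimes k}$. The K\"unneth formula and the Koszul sign rule therefore give
$$H^*_c(A,Q\otimes L)\cong\bigoplus_{a+b=k}\textstyle\bigwedge^aH^+\otimes\Sym^bH^-.$$
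For general $L$ we have $H^-=0$ and $\dim H^+=c<k$, so the right side is zero. By Lemma \ref{negl} it is zero for all $L$ outside a small set.

For such $L$, the vanishing of $\Sym^kH^-$ gives $H^-=0$, and hence $\dim H^+=c$. Semicontinuity gives $h^0(P,L)\ge c$. So all the cohomology lies in degree zero.
\end{proof}

\subsection{The jump loci}

\begin{proof}[Proof of Theorem \ref{jump}]
We first show, by induction on $\dim A$, that for $K\in\cN(A)$ the set $\{L:h^i(K,L)\ge k\}$ is a finite union of torsion cosets. If $k$ is at most the generic value, this set is all of $\Char(A)$. Otherwise Proposition \ref{GV} shows that it lies in a finite union of cosets $L_0\cdot\Char(A/B)$ with $B\ne0$ and $L_0$ of finite order. On such a coset we have
$$h^i(K,L_0\otimes q^*L')=h^i\big(Rq_!(K\otimes L_0),L'\big),$$
and $Rq_!(K\otimes L_0)\in\cN(A/B)$. So the induction hypothesis applies.

For the theorem we may assume that $Y$ is connected, of dimension $e$. Let $a\colon Y\to A$ be the Albanese map to a semi-abelian variety. Pull-back by $a$ identifies $\Char(A)$ with the identity component of $\Char(Y)$. Every component of $\Char(Y)$ contains a point $L_0$ of finite order. Poincar\'e duality gives
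$$\dim H^i(Y,M\otimes L_0\otimes a^*L)=h^{2e-i}\big(Ra_!(M^\vee\otimes L_0^{-1}),L^{-1}\big).$$
The complex on the right lies in $\cN(A)$, so the first paragraph applies.
\end{proof}

\section{Deformation to coefficients of finite order}\label{sec_def}

\subsection{Globally nilpotent subsystems persist}

\begin{para}
Let $f\colon Y\to X$ be good, and let $M$ be a globally nilpotent local system on $Y$. Let $T$ be a diagonalizable group, with a homomorphism $T\to\Char(Y)$ written $t\mapsto L_t$. Put
$$H^i_t=R^if_*(M\otimes L_t).$$
\end{para}

\begin{theorem}\label{persist}
Let $W$ be a globally nilpotent local system on $X$ that embeds in $H^n_t$. For all $t'$ in a Zariski open neighbourhood of $t$ in $Z(t)$, the system $W$ embeds in $H^n_{t'}$, and $\rk H^n_{t'}=\rk H^n_t$. In particular, this holds for some $t'$ of finite order.
\end{theorem}

\begin{proof}
By the Lefschetz theorem there is a smooth connected affine curve $C$ with a map $C\to X$ that is surjective on fundamental groups. Fix $x\in C$, and put $Y_C=Y\times_XC$. Consider the functions of $t'\in T$ given by
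\begin{equation}\label{dims}
\dim H^i(Y_x,M\otimes L_{t'})\quad\text{and}\quad\dim H^i(Y_C,f^*W^\vee\otimes M\otimes L_{t'}).
\end{equation}
Both $M|_{Y_x}$ and $(f^*W^\vee\otimes M)|_{Y_C}$ are globally nilpotent. By Theorem \ref{jump}, the set where one of these functions is at least a given number is a finite union of torsion cosets. If such a set contains $t$, then it contains $Z(t)$; if not, it misses a neighbourhood of $t$. Hence all the functions \eqref{dims} are constant on an affine open neighbourhood $Z^\circ$ of $t$ in $Z(t)$. In particular, $r_i=\rk H^i_{t'}$ is constant on $Z^\circ$.

Put $b_i(t')=\dim\Hom(W,H^i_{t'})$. This is also $\dim H^0(C,W^\vee\otimes H^i_{t'})$, by the choice of $C$. Since $C$ has the homotopy type of a graph, the Leray spectral sequence gives
\begin{align*}
\dim H^i(Y_C,f^*W^\vee\otimes M\otimes L_{t'})&=b_i(t')+\dim H^1(C,W^\vee\otimes H^{i-1}_{t'})\\
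&=b_i(t')+b_{i-1}(t')-\chi(C)\,r_{i-1}\rk W.
\end{align*}
By induction on $i$, every $b_i$ is constant on $Z^\circ$.

Let $\mathcal L$ be the tautological local system of free rank one $\cO(Z^\circ)$-modules on $Y$. The perfect complex $R\Gamma(Y_x,M\otimes\mathcal L)$ has fibrewise cohomology of constant dimension, and $Z^\circ$ is reduced. Therefore $\mathcal H=H^n(Y_x,M\otimes\mathcal L)$ is a vector bundle on $Z^\circ$. It carries an action of $\pi_1(X,x)$, and its fibre at $t'$ is the monodromy representation of $H^n_{t'}$.

Choose generators $\gamma_1,\dots,\gamma_l$ of $\pi_1(X,x)$, and consider the map of vector bundles
$$W_x^\vee\otimes\mathcal H\longrightarrow(W_x^\vee\otimes\mathcal H)^{\oplus l},\qquad\phi\mapsto(\gamma_j\phi-\phi\gamma_j)_j.$$
Its kernel on the fibre at $t'$ is $\Hom(W,H^n_{t'})$, which has constant dimension. These kernels thus form a subbundle, and the given embedding at $t$ extends to a section of it. Injectivity is an open condition, so the first assertion follows. The second holds because points of finite order are dense in $Z(t)$.
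\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $Y$ is connected and $V$ is irreducible. The Zariski closure of the monodromy of $V$ is reductive and virtually solvable, so its identity component is a torus. By Clifford's theorem, $V=\pi_*V_1$ for a connected finite \'etale cover $\pi\colon Y_1\to Y$ and an irreducible local system $V_1$ with finite projective monodromy.

Let $r=\rk V_1$. The identity component of $\Char(Y_1)$ is divisible and of finite index. Hence there is $L\in\Char(Y_1)$ such that $\det V_1\otimes L^{-r}$ has finite order. Then $M=V_1\otimes L^{-1}$ has finite monodromy. Replacing $Y$ by $Y_1$, we may assume that $V=M\otimes L$.

The system $H=R^nf_*V$ is globally nilpotent by hypothesis. Apply Theorem \ref{persist} with $T=\Char(Y)$ and $W=H$. Since the ranks agree, we obtain an isomorphism
$$H\cong R^nf_*(M\otimes L')$$
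for some $L'$ of finite order.

The local system $M\otimes L'$ is irreducible, with finite monodromy group $G$. Let $h\colon Y'\to X$ be the composite of the corresponding $G$-cover of $Y$ with $f$. After shrinking $X$, equivariant resolution makes $h$ good in a way compatible with $G$. One isotypic part of $R^nh_*\C$ is a direct sum of $r$ copies of $H$. This part has vanishing $p$-curvatures, so Theorem \ref{katz} shows that $H$ has finite monodromy.
\end{proof}

\subsection{Geometric origin}

\begin{para}\label{elem}
Let $V$ have virtually solvable monodromy. By the Lie--Kolchin theorem there is a finite \'etale surjection $\pi\colon Y'\to Y$ such that, on each component of $Y'$, the system $\pi^*V$ is an iterated extension of rank one local systems. Put $h=f\circ\pi$, and shrink $X$ so that $h$ is good. We call a local system on $X$ \emph{elementary} if it has the form
\begin{equation}\label{elemeq}
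R^{n_1}h_*L_1\otimes\dots\otimes R^{n_k}h_*L_k\otimes\Lambda,
\end{equation}
with $L_i\in\Char(Y')$ and $\Lambda\in\Char(X)$.
\end{para}

\begin{proposition}\label{embed}
Every irreducible globally nilpotent object $W$ of $\langle R^\bullet f_*V\rangle^\otimes$ embeds in an elementary system \eqref{elemeq} in which the $L_i$ and $\Lambda$ have finite order.
\end{proposition}

\begin{proof}
Consider the local systems all of whose constituents occur in elementary systems. This class contains each $R^nf_*V$, because $V$ is a summand of $\pi_*\pi^*V$. It is closed under sums, subquotients and tensor products. It is closed under duals, because an elementary system $N$ of rank $r\geq1$ satisfies
$$N^\vee\cong\textstyle\bigwedge^{r-1}N\otimes(\det N)^{-1}\subset N^{\otimes(r-1)}\otimes(\det N)^{-1}.$$
Hence $W=N_2/N_1$ for subsystems $N_1\subset N_2$ of an elementary system $N$.

Let $s=\rk N_1$. The exterior product gives an embedding
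\begin{equation}\label{plucker}
W\hookrightarrow\textstyle\bigwedge^{s+1}N\otimes(\det N_1)^{-1}\subset N^{\otimes(s+1)}\otimes(\det N_1)^{-1}.
\end{equation}
So $W$ embeds in an elementary system, which we write as \eqref{elemeq}.

Let $h^{(k)}\colon Y^{(k)}\to X$ be the $k$-th fibre power of $h$, and put $m=n_1+\dots+n_k$. By the K\"unneth formula, \eqref{elemeq} is a summand of $R^mh^{(k)}_*L_t$. Here
$$t=(L_1,\dots,L_k,\Lambda)\in T=\Char(Y')^k\times\Char(X),$$
and $L_t$ is the tensor product of the pull-backs of the entries of $t$ to $Y^{(k)}$. Theorem \ref{persist}, with $M$ trivial, embeds $W$ in $R^mh^{(k)}_*L_{t'}$ for some $t'\in T$ of finite order. By the K\"unneth formula again, the target is a direct sum of elementary systems with data of finite order. As $W$ is irreducible, it embeds in one of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BD}]
The preceding proof embeds $W$ in $R^mh^{(k)}_*L_{t'}$ with $L_{t'}$ of finite order. This is a summand of the $m$-th direct image of the constant sheaf on a finite \'etale cover of $Y^{(k)}$.
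\end{proof}

\section{The case of families of curves}\label{sec_curves}

\subsection{Reduction to abelian schemes}

For abelian schemes the conjecture is known for all subquotients.

\begin{theorem}[Andr\'e]\label{abelian}
Let $\alpha\colon J\to X$ be an abelian scheme. A subquotient of a tensor power of $R^1\alpha_*\C$ with vanishing $p$-curvatures has finite monodromy.
\end{theorem}

This is \cite[Thm.~16.2.1]{A04}, applied to the fibre powers of $J$. The hypothesis there is that one fibre has connected motivic Galois group, which holds for abelian varieties by \cite[Thm.~0.6.2]{A96}.

\begin{proof}[Proof of Theorem \ref{curves}]
Let $H$ be an object of $\langle R^\bullet f_*V\rangle^\otimes$ with vanishing $p$-curvatures, and let $W$ be a constituent of $H$. By Proposition \ref{embed}, $W$ embeds in a system \eqref{elemeq} with data of finite order. Choose a finite \'etale cover $Y''\to Y'$ trivializing all the $L_i$, and let $h''\colon Y''\to X$ be the structure map. Then $W$ embeds in
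$$R^{n_1}h''_*\C\otimes\dots\otimes R^{n_k}h''_*\C\otimes\Lambda.$$

The fibres of $h''$ have dimension at most one. Replace $X$ by a connected finite \'etale cover of a dense open subset, chosen so that $\Lambda$ is trivial and so that the monodromy fixes the components of the fibres and their points at infinity. Then $R^0h''_*\C$ and $R^2h''_*\C$ are constant. Moreover, $R^1h''_*\C$ is an extension of a constant system by $R^1\alpha_*\C$, where $\alpha\colon J\to X$ is the Jacobian of the compactified family.

The pull-back of $W$ is semisimple, by Clifford's theorem. Each of its irreducible summands is a constituent of a tensor power of $R^1\alpha_*\C$ and has vanishing $p$-curvatures. By Theorem \ref{abelian}, $W$ has finite monodromy.

This holds for every constituent of $H$, so the monodromy of $H$ is virtually unipotent. Theorem \ref{solv} now shows that it is finite.
\end{proof}

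\section{The exponential case}\label{sec_exp}

\subsection{Statement and a comparison lemma}

\begin{para}
Let $g$ be a regular function on $Y$, and let $(E,\nabla)$ be the connection of a local system $V$. We write $V\otimes e^g$ for $(E,\nabla+dg)$, and $H^n(V,g)$ for its $n$-th Gauss--Manin module relative to $f$. These modules are holonomic. After shrinking $X$, they are vector bundles with possibly irregular connections, and their formation commutes with base change.
\end{para}

\begin{theorem}\label{exp}
Let $V$ have virtually solvable monodromy.
\begin{enumerate}
\item If $V$ is semisimple and $H^n(V,g)$ has vanishing $p$-curvatures, then $H^n(V,g)$ is regular and has finite monodromy.
\item Every irreducible globally nilpotent subquotient of $H^n(V,g)$ is of geometric origin.
\end{enumerate}
\end{theorem}

We replace $e^g$ by a square root, in the spirit of the relation between Fourier transform and middle convolution in \cite{K96}. For $t\in\C$, let $f_t$ be the restriction of $f$ to $Y-g^{-1}(t)$.

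\begin{lemma}\label{kummer}
Let $V$ be any local system, and let $W$ be a regular connection that embeds in $H^n(V,g)$. There is $t\in\C$ such that, over a dense open subset of $X$, the local system
$$H'=R^nf_{t*}\big(V\otimes(g-t)^{1/2}\big)$$
contains $W$ and has the same rank as $H^n(V,g)$.
\end{lemma}

\begin{proof}
Let $u$ be the coordinate on $\bA^1$. For a perverse sheaf $P$ on $\bA^1$ that is lisse near $t$, put
$$\Phi(P)=H^0_{\mathrm{dR}}(\bA^1,P\otimes e^u),\qquad\Psi(P)=H^0\big(\bA^1-\{t\},P\otimes(u-t)^{1/2}\big).$$
In the first formula $P$ is viewed as a regular holonomic $\mathcal D$-module, and de Rham cohomology is indexed as for perverse sheaves.

In both cases the cohomology in other degrees vanishes. Indeed, the curves are affine, and the twist leaves no non-zero horizontal section. By the index formula, both spaces have dimension $\chi(\bA^1,P)+r$, where $r$ is the generic rank of $P$. So $\Phi$ and $\Psi$ are exact functors that give spaces of the same dimension.

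The subquotients of direct sums of copies of finitely many given $P$ form the category of finite-dimensional modules over a finite-dimensional algebra \cite[2.14]{D90}. An exact linear functor from this category to finite-dimensional vector spaces is represented by a projective module. That module is determined by the dimensions of the values of the functor on simple objects. Hence $\Phi\cong\Psi$ on any such category.

We may assume that $X$ is affine and of positive dimension. Choose a dense open subset $U\subset X\times\bA^1$ such that $f_t$ is good over the slice $U_t\subset X$. Let $k\subset\C$ be a countable field over which $X$ and $U$ are defined. Choose a linear curve section $C\subset X$ and a point $x\in C$, generic over $k$. Consider the restriction map
$$\beta\colon K_C=Rg_*\big((f^*W^\vee\otimes V)|_{Y_C}\big)\longrightarrow W_x^\vee\otimes K_x,\qquad K_x=Rg_*(V|_{Y_x}).$$
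Choose $t$ transcendental over the field of definition of $(C,x)$ over $k$, and such that $K_C$ and $K_x$ are lisse near $t$. Then $(C,x)$ is generic over $k(t)$. So $x\in U_t$, and $\pi_1(C\cap U_t)\to\pi_1(U_t)$ is surjective.

The fibres at $x$ of $H^n(V,g)$ and $H'$ are $\Phi(\pH^nK_x)$ and $\Psi(\pH^nK_x)$. This gives the equality of ranks. The map $\Phi(\pH^n\beta)$ is the restriction map
$$H^n_{\mathrm{dR}}(Y_C,f^*W^\vee\otimes V\otimes e^g)\longrightarrow\Hom\big(W_x,H^n(V,g)_x\big).$$
As $C$ is an affine curve, the Leray spectral sequence degenerates. The image of this map therefore contains the value at $x$ of the given embedding.

Since $\Phi\cong\Psi$, the image of $\Psi(\pH^n\beta)$ contains an injective map $W_x\to H'_x$. This map is the restriction of a cohomology class on $Y_C-g^{-1}(t)$, so it commutes with $\pi_1(C\cap U_t,x)$. It therefore commutes with $\pi_1(U_t,x)$.
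\end{proof}

\subsection{Proof of Theorem \ref{exp}}

\begin{proof}
(1) By \ref{facts}, the connection $W=H^n(V,g)$ is regular. Lemma \ref{kummer} identifies it with $H'$. The local system $V\otimes(g-t)^{1/2}$ is semisimple and has virtually solvable monodromy, so Theorem \ref{main} applies.

(2) Let $W$ be such a subquotient; it is regular by \ref{facts}. As in \ref{elem}, we reduce to the case where $V=L$ has rank one.

After shrinking $X$, choose a finite \'etale map $\nu$ from $X$ to the complement of a hypersurface in an affine space. Then $W$ is a constituent of $\nu^*W'$ for some constituent $W'$ of $\nu_*W$. The system $W'$ is globally nilpotent by Proposition \ref{push}, and it is a subquotient of the Gauss--Manin module of $L\otimes e^g$ relative to $\nu\circ f$. It suffices to treat $W'$. We may thus assume that $X$ is the complement of a hypersurface in an affine space.

Every line bundle on $X$ is now trivial, and every closed one-form on $X$ is the sum of an exact form and a linear combination of forms $d\log\varphi$. So every rank one connection on $X$ has the form $\Lambda\otimes e^{g_0}$, with $\Lambda\in\Char(X)$ and $g_0\in\cO(X)$. The construction \eqref{plucker} embeds $W$ in
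$$H^n(L,g)^{\otimes k}\otimes\Lambda\otimes e^{g_0}$$
for suitable $k$, $\Lambda$ and $g_0$. By the K\"unneth formula this is a summand of $H^{nk}(\widetilde L,\widetilde g)$, for a rank one local system $\widetilde L$ and a function $\widetilde g$ on the $k$-th fibre power of $Y$. Lemma \ref{kummer} embeds $W$ in a direct image of a rank one local system, and Theorem \ref{BD} applies.
\end{proof}

\section{Examples}\label{sec_ex}

\subsection{Euler integrals on a curve of positive genus}

\begin{example}
Let $C$ be a smooth projective curve of genus $g\ge1$. Let $F(u,x)$ be a non-zero rational function on $C\times\bA^1$, and let $Y$ be the complement of its zeros and poles. Fix $\lambda\in\mathbb Q$. For $\Lambda\in\Char(C)\cong(\C^\times)^{2g}$, put
$$H_\Lambda=R^1f_*(\Lambda\otimes F^\lambda),$$
where $f$ is the projection to the $x$-line, restricted to a suitable dense open subset.

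The system $\Lambda$ extends to every blow-up of $C\times\bP^1$. On a normal crossings model, all local monodromies of $\Lambda\otimes F^\lambda$ therefore have finite order. It follows that the local monodromies of $H_\Lambda$ are quasi-unipotent for every $\Lambda$. So the conclusion of Katz's local monodromy theorem \cite[Thm.~13.0]{K70} holds for all $\Lambda$, and puts no restriction on $\Lambda$.

By Theorem \ref{persist} and Proposition \ref{push}, $H_\Lambda$ is globally nilpotent if and only if $H_\Lambda\cong H_{\Lambda'}$ for some $\Lambda'$ of finite order. Suppose that only finitely many $\Lambda'$ satisfy $H_{\Lambda'}\cong H_\Lambda$. If $H_\Lambda$ is globally nilpotent, then $Z(\Lambda)$ must be a point, so $\Lambda$ itself has finite order. Corollary \ref{lie} describes the Lie algebra of the differential Galois group of $H_\Lambda$ for every $\Lambda$.
\end{example}

\subsection{Coefficients of infinite order with finite monodromy}

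\begin{example}\label{ex2}
Let $C$ be a smooth projective curve of genus at least two, and let $\pi\colon X'\to X$ be a finite \'etale cover. Take $Y=X'\times C$, and let $L$ be the pull-back of any $\Lambda\in\Char(C)$. Then
$$R^1f_*L=\pi_*\C\otimes H^1(C,\Lambda)$$
is non-zero and has finite monodromy, whatever the order of $\Lambda$. The deformation in Theorem \ref{persist} is therefore needed.

On the same curve, let $M$ be a rank one local system of infinite order. The locus where $H^0(C,M\otimes L)\ne0$ is the single point $M^{-1}$. So the hypothesis on $M$ in Theorem \ref{jump} cannot be replaced by a condition on local monodromy. In rank one, that theorem contains the second assertion of Theorem \ref{solv}.
\end{example}

\end{document}
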